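# Contiguity classes of sparse latent and stochastic block models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider latent and stochastic block models with bounded average degree, any number of groups and any positive connectivity matrix. We determine when two such models can be told apart from one observation. To each model we attach its *visible quotient*, obtained by merging the groups that the posterior distribution does not separate. Except at finitely many densities, a model and its visible quotient are mutually contiguous. Two models are mutually contiguous if their visible quotients are isomorphic, and asymptotically singular otherwise. Earlier contiguity theorems compare a block model with an Erdős–Rényi graph. Here the reference model may itself have recoverable groups, so that its likelihood is not explicit.

**Keywords:** contiguity; equitable partition; identifiability; latent block model; posterior distribution; stochastic block model

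## 1. Introduction

Stochastic block models (SBMs) and latent block models (LBMs) describe a graph or a data matrix through latent groups attached to its nodes, or to its rows and columns. Mariadassou and Matias [15] treat both at once. They show that the groups posterior distribution, computed near the true parameter, concentrates on the true configuration up to symmetries. Their result requires an average degree much larger than $\log n$, and it is applied through a consistent estimator. For diverging degrees there are consistent estimators of the parameter [4, 6] and of the number of groups [7].

When the degree is bounded, distinct parameters may generate graphs that no test tells apart. One then has to know which parameters these are. Bollobás and Riordan [5, Question 6.2] ask which kernels give the same sparse random graph, for a notion of equivalence based on edit distance. Abbe [1] asks what can be learned about a general sparse SBM. Local statistics do not settle the matter. They identify a kernel up to fractional isomorphism [13], whereas the whole graph often reveals more.

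The known answers concern the comparison with an Erdős–Rényi graph. Contiguity below the recovery threshold was proved by Mossel, Neeman and Sly [18] for two symmetric groups. Banks et al. [3] obtained it in a smaller region for more groups, and Coja-Oghlan et al. [8] in the disassortative case. The closest result to ours is due to Mossel, Sly and Sohn [20], who cover all SBMs whose groups have the same expected degree and cannot be recovered at all. These proofs compute second moments against a reference measure with an explicit likelihood. They do not apply when part of the group structure is recoverable, which happens as soon as two groups have different expected degrees.

We classify all sparse SBMs and LBMs up to contiguity, outside finitely many critical densities (Theorem 1). The complete invariant is a smaller block model, the visible quotient. It is defined from the fixed point of density evolution with the largest Bethe entropy. This choice of fixed point was predicted in [10] and justified in [9] under a convexity assumption; see also [11]. Section 4 proves the form of it that we need.

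The main step bounds, uniformly in $n$, the Kullback–Leibler divergence between a model and its quotient. We gradually replace edges by independent side information, along a path on which both posterior distributions keep the same limit. The derivative of the divergence then reduces to a quadratic term in the difference between the two posteriors. This term has no sign. We bound it by the divergence itself, using additive statistics that have the same law in both models, and conclude by Gronwall's lemma.

Several tools are borrowed: the interpolation of Guerra [12], the cavity scheme of Aizenman, Sims and Starr [2], revealing labels to decorrelate the posterior [9, 17], the monotonicity of the Bethe functional under channel degradation [14], the blowing-up lemma [16] and reverse hypercontractivity [19]. We do not treat the critical densities, and we do not identify the limit law of the likelihood ratio. Our tests are not computationally efficient.

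Section 2 defines the model and the visible quotient. Section 3 gives the classification, with examples. Section 4 studies the groups posterior distribution, and Section 5 proves contiguity. Technical proofs are in the Appendix.

## 2. Model and notation

### 2.1. Model and assumptions

Let $\mathcal Q$ be a finite set of groups, divided into one or several *sides*. A parameter is a pair $\theta=(\alpha,C)$, where $\alpha$ is a positive probability vector on $\mathcal Q$ and $C$ is a symmetric matrix with positive entries. The labels $Z_1,\dots,Z_n$ are i.i.d. with law $\alpha$. Given the labels, each pair $\{i,j\}$ is an edge independently with probability $C_{Z_iZ_j}/n$. We observe the graph and the side of each label. We write $\mathbb P_\theta$ for the law of these data, and $t\theta=(\alpha,tC)$.

**Stochastic block model.** There is one side.

**Latent block model.** There are two sides, the rows and the columns, and $C$ is constant within each side. Edges within a side carry no information and may be added or erased at will.

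Two parameters are *isomorphic* if they differ by a relabelling of the groups that preserves the sides. A test is *consistent* if both its error probabilities tend to zero.

In the proofs, the number of edges between $i$ and $j$ is Poisson with mean $C_{Z_iZ_j}/n$. Erasing multiplicities gives a graph within total variation distance $O(n^{-1/2})$ of the original one. Conversely, a simple graph with $O(n)$ edges has a Bernoulli probability at most a constant times its Poisson probability. Contiguity and consistent tests therefore pass from the Poisson model to the original one.

Products and exponentials of vectors are taken coordinatewise. We write $|z|$ and $\|z\|$ for the $\ell^1$ and Euclidean norms, $[z]=z/|z|$, and $e_q$ for the basis vectors. The symbol $\operatorname{avg}$ denotes an average over nodes or pairs of nodes. The positive constants $K$ and $c$ do not depend on $n$ and may change from line to line.

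### 2.2. Equivalent groups

A partition $\mathcal P$ of $\mathcal Q$ that refines the sides is *equitable* if, for all blocks $A,B$,
$$\bar C_{AB}=\frac1{\alpha(B)}\sum_{l\in B}C_{ql}\alpha_l$$
does not depend on $q\in A$. The *quotient* $\theta/\mathcal P$ has the blocks as groups, with proportions $\alpha(A)$ and matrix $\bar C$. Any parameter isomorphic to it is also called a quotient of $\theta$.

Put $(\Pi x)_q=\alpha_q\,x(A)/\alpha(A)$ for $q\in A$, and $\xi=I-\Pi$. A vector is *coarse* if $\xi x=0$. Equitability and the symmetry of $C$ show that, for coarse $y$, the map $x\mapsto y\,Cx$ commutes with $\Pi$.

### 2.3. Most likely states

Let $\Delta$ be the set of probability vectors on $\mathcal Q$ supported on a single side. Functions on $\Delta$ are extended by $V(z)=|z|V([z])$. A *state* is a probability measure on $\Delta$ with mean $\alpha$. It is the law of the posterior of a label given some observation. The state $\iota=\sum_q\alpha_q\delta_{e_q}$ corresponds to observing the label.

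We write $\nu\preceq\nu'$ if $\nu(V)\le\nu'(V)$ for all continuous $V$ that are convex on each side. By Strassen's theorem [21], there is then a coupling $(y,x)$ of $\nu$ and $\nu'$ with $\mathbb E[x\mid y]=y$. With $V_2(x)=\|x\|^2$, put $\mathsf d(\nu,\nu')=|\nu'(V_2)-\nu(V_2)|$. For comparable states this equals $\mathbb E\|x-y\|^2$, so that
$$|\nu'(V)-\nu(V)|\le K\,\mathsf d(\nu,\nu')\sup\|D^2V\|. \tag{1}$$

Let $\lambda$ be a finite measure on $\Delta$, and $\bar\lambda=\int x\,d\lambda$. Observe the side of $Z\sim\alpha$ and a Poisson process with intensity $(Cx)_Z\,\lambda(dx)$. The resulting state is
$$T\lambda(V)=\sum_{\mathsf s}\sum_{k\ge0}\frac1{k!}\int V\Big(1_{\mathsf s}\,\alpha\,e^{-C\bar\lambda}\prod_{i\le k}Cx_i\Big)\,\lambda^{\otimes k}(dx), \tag{2}$$
where $\mathsf s$ ranges over the sides. The map $T$ is weakly continuous and preserves $\preceq$.

Let $\mathcal H(x)$ be the entropy of $x$, and $\varphi(u)=u\log u$. The *Bethe entropy* of a state is
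$$\mathcal B(\nu)=T\nu(\mathcal H)-\tfrac12\mathcal E(\iota-\nu,\iota-\nu),\qquad \mathcal E(\nu,\nu')=\iint\varphi(x^\top Cx')\,\nu(dx)\nu'(dx').$$
A fixed point of $T$ is *optimal* if it maximizes $\mathcal B$ among fixed points and is $\preceq$-maximal among the maximizers. One exists, since the fixed points form a nonempty compact set.

**Lemma 1.** *Let $\mu=T\mu$. Write $q\sim l$ if $x_q/\alpha_q=x_l/\alpha_l$ for $\mu$-almost every $x$. Then $q\sim l$ if and only if $q,l$ are on the same side and $(Cx)_q=(Cx)_l$ almost surely. The classes form an equitable partition, and the support of $\mu$ spans the coarse vectors.*

*Proof.* The terms $k=0,1$ of (2) give one implication, and the whole formula gives the other. The side indicators and the vectors $Cx$, with $x$ in the support, therefore generate the algebra of block-constant vectors. By (2), the support spans all coarse vectors. Hence $C$ maps coarse vectors to block-constant ones, which is equitability. ∎

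**Definition 1.** If $\mu$ is optimal, the partition $\mathcal P$ of Lemma 1 is a *visible partition* of $\theta$, and $\theta/\mathcal P$ is a *visible quotient*. The parameter $\theta$ is *non-critical* if all visible partitions of $t\theta$, for $t$ in a neighbourhood of $1$, have the same number of blocks.

States carried by coarse vectors are identified with the states of $\theta/\mathcal P$. This identification commutes with $T$ and changes $\mathcal B$ by a constant. So $\mu$ is also optimal for $\theta/\mathcal P$.

## 3. Classification of sparse block models

The classification rests on two propositions. In both, $\mathcal P$ is a visible partition of $\theta$.

**Proposition 1.** *For $t<1$, the laws $\mathbb P_{t\theta}$ and $\mathbb P_{t\theta/\mathcal P}$ are mutually contiguous.*

**Proposition 2.** *If $t>1$ and $\theta/\mathcal P$ is not a quotient of $\theta'$, there is a consistent test between $t\theta$ and $t\theta'$.*

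They are proved in Section 5 and in the Appendix, respectively.

**Theorem 1.**

1. *If $\theta$ has $Q$ groups, then $t\theta$ is critical for at most $Q-1$ values of $t>0$.*
2. *If $\theta$ is non-critical, its visible quotient $\bar\theta$ is unique up to isomorphism, and $\mathbb P_\theta$ and $\mathbb P_{\bar\theta}$ are mutually contiguous.*
3. *Let $\theta,\theta'$ be non-critical, with any numbers of groups. If $\bar\theta$ and $\bar\theta'$ are isomorphic, then $\mathbb P_\theta$ and $\mathbb P_{\theta'}$ are mutually contiguous. Otherwise there is a consistent test between them.*

There is thus no intermediate behaviour between contiguity and singularity. The theorem assumes nothing about expected degrees, symmetry, or the signs of the eigenvalues of $C$. The visible groups may be recoverable only at exponential cost.

**Corollary 1.** *Let $\theta$ be non-critical. A property of the data holds with probability tending to one under $\theta$ if and only if it does under $\bar\theta$. If a function of the parameter has an estimator consistent at both $\theta$ and $\bar\theta$, it takes the same value at both. In particular, if $\bar\theta$ has fewer groups than $\theta$, no estimator of the number of groups is consistent at both.*

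**Example 1.** When $\bar\theta$ has one group, part 2 gives contiguity with an Erdős–Rényi graph, the situation of [3, 8, 18, 20].

**Example 2.** Take $\alpha_1=\alpha_2$ and
$$C=\begin{pmatrix}a&b&u\\ b&a&u\\ u&u&v\end{pmatrix},$$
where group 3 has a different expected degree from the other two. The only equitable partitions are $\{\{1,2\},\{3\}\}$ and the discrete one. There is therefore a single threshold $t^\star\in[0,\infty]$. Below it, $t\theta$ is mutually contiguous with the two-group model in which $a$ and $b$ are replaced by their average. Above it, $t\theta$ can be consistently tested against every two-group model. Group 3 is partly recoverable at all densities, so the results of Example 1 do not apply.

**Remark 1.** The theorem also holds for LBMs with deterministic numbers of rows and columns in fixed proportions. With probability tending to one, such a matrix of size $n$ is contained in our model of size $n+n^{2/3}$ and contains our model of size $n-n^{2/3}$. The small change of density is absorbed by deleting edges at random, since the parameters are non-critical.

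*Proof of Theorem 1.* For each $t$, choose a visible partition $\mathcal P_t$ of $t\theta$. Let $t<t'<t''$. By Proposition 1, there is no consistent test between $t'\theta$ and $t'\theta/\mathcal P_{t''}$. By Proposition 2, $\theta/\mathcal P_t$ is then a quotient of $\theta/\mathcal P_{t''}$.

The number of blocks is thus nondecreasing in $t$, whatever the choices, and two of these quotients with the same number of groups are isomorphic. This proves part 1 and the uniqueness in part 2. Contiguity follows from Proposition 1 applied to $t\theta$ with $t$ slightly above $1$. This also gives the first half of part 3.

If $\bar\theta$ and $\bar\theta'$ are not isomorphic, we may assume that $\bar\theta$ is not a quotient of $\bar\theta'$. Proposition 2, applied to $t\theta$ with $t$ slightly below $1$, gives a consistent test between $\theta$ and $\bar\theta'$. By part 2, it is also consistent against $\theta'$. ∎

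## 4. Groups posterior distribution

From now on, $\mu$ is an optimal state of $\theta$ and $\mathcal P$ is its partition. We write $\bar Z_i$ for the block of $Z_i$, and $V_0(x)=\|\xi x\|^2$.

### 4.1. Perturbed observations

Let $J$ be the matrix of ones and $C_\beta=C-\beta J$, for $0\le\beta\le\frac12\min C$. Let $\mathcal C=[K_0^{-1},K_0]^{\mathcal P}$, with $K_0>1$ so large that $\mathcal C$ contains $\bar C_\beta x$ for all probability vectors $x$. Let $dv$ be the uniform law on $\mathcal C$.

A *setting* $a=(s,h,p,\beta,\varepsilon)$, with bounded nonnegative coordinates and $\varepsilon\le\frac12$, defines an observation $\mathcal O$. It consists of the sides and of the following data, independent given the labels.

- *Edges:* a Poisson number with mean $s(C_\beta)_{Z_iZ_j}/n$ for each pair.
- *Half-edges:* at each node $i$, a Poisson process on $\Delta$ with intensity $h\,(Cy)_{Z_i}\,\mu(dy)$.
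- *Hints:* at each node $i$, a Poisson process on $\mathcal C$ with intensity $p\,v_{\bar Z_i}\,dv$.
- *Pins:* each label is revealed with probability $\varepsilon$.

Half-edges and hints depend only on the blocks. Increasing any coordinate of $a$ makes the observation more informative; for $\beta$, this is seen by adding independent edges. Our path of settings is
$$a_s=(s,1-s,0,0,0).$$

Let $x_i$ be the posterior of $Z_i$, let $\hat\mu=\operatorname{avg}\delta_{x_i}$, and let $\bar\mu_n(a)=\mathbb E\hat\mu$. Let $\Gamma_{ij}$ be the posterior covariance of $e_{Z_i}$ and $e_{Z_j}$. For $w=(w_1,\dots,w_l)$, let $\pi_w$ be the joint posterior of $Z_{w_1},\dots,Z_{w_l}$. The nodes $w_i$ are always i.i.d. uniform.

Let $\kappa_a$ be the state given by the side, half-edges, hints and pin of one node. For a probability measure $\nu$ on $\Delta$, define the state
$$T_a\nu(V)=\sum_{k\ge0}\frac{s^k}{k!}\int V\Big(y\,e^{-sC_\beta\bar\nu}\prod_{i\le k}C_\beta x_i\Big)\,\kappa_a(dy)\,\nu^{\otimes k}(dx).$$
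Then $T_{a_s}\nu=T(s\nu+(1-s)\mu)$, so $\mu$ is fixed by every $T_{a_s}$. When $p=\beta=0$, put
$$\mathcal B_a(\nu)=T_a\nu(\mathcal H)-\tfrac s2\mathcal E(\iota-\nu,\iota-\nu),\qquad F_n(a)=\tfrac1nH(Z\mid\mathcal O).$$
The chain rule for mutual information gives
$$\partial_\varepsilon F_n=-\frac{\bar\mu_n(\mathcal H)}{1-\varepsilon},\qquad \partial_hF_n=\mathcal E(\bar\mu_n-\iota,\mu),\qquad \partial_sF_n=\frac1{n^2}\sum_{i<j}\big\{\mathbb E\varphi(W_{ij})-\mathcal E(\iota,\iota)\big\}, \tag{3}$$
where $W_{ij}=\mathbb E[C_{Z_iZ_j}\mid\mathcal O]$. In the same way, the derivative of $T\lambda(\mathcal H)$ in a direction $\lambda'$ is $\mathcal E(T\lambda-\iota,\lambda')$. Hence, for a difference of states $d$,
$$D\mathcal B_a(\nu)[d]=s\,\mathcal E(T_a\nu-\nu,d). \tag{4}$$

The next two lemmas concern states only.

**Lemma 2.** *Let $0<s<1$. If $\nu\ne\mu$ is a fixed point of $T_{a_s}$ comparable with $\mu$, then $\mathcal B_{a_s}(\nu)<\mathcal B_{a_s}(\mu)$.*

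**Lemma 3.** *Let $s_1<1$ and $\zeta>0$. There is an integer $R$ such that the following holds for $s\le s_1$, for $a$ close enough to $a_s$, and for states $\nu,\nu'$ close enough to $\mu$.*

1. *If $\nu,\nu'$ are comparable, then $\mathsf d(T_a^R\nu,T_a^R\nu')\le\frac12\mathsf d(\nu,\nu')$.*
2. *If $\varepsilon=0$, then $T_a^R\nu(V_0)\le\zeta\,\nu(V_0)$.*

The quantity $T_a^R\mu(V_2)$ is Lipschitz in $a$. So part 1 shows that a fixed point $\nu$ of $T_a$, close to $\mu$ and comparable with it, satisfies
$$\mathsf d(\nu,\mu)\le K|a-a_s|. \tag{5}$$

### 4.2. Limits along subsequences

An observation is *$\eta$-near* $a$ if it comes from a setting within $\eta$ of $a$, with two possible modifications. Up to $\eta n$ further labels may be revealed. The edges at one node may be thinned, and the other data at this node erased.

We say that *the posterior converges to $\nu$ at $a$* if, for every weak neighbourhood $\mathcal W$ of $\nu$, there is $\eta>0$ such that
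$$\mathbb P(\hat\mu\notin\mathcal W)\le e^{-\eta n}$$
for all large $n$ and all observations $\eta$-near $a$.

This convergence forces decorrelation. Revealing $Z_{w_1},\dots,Z_{w_l}$ increases $\hat\mu(V_2)$, in conditional mean, by at least $\operatorname{avg}_i\|\operatorname{Cov}(e_{Z_w},e_{Z_i}\mid\mathcal O)\|^2$. Moreover,
$$\Big|\pi_w-\bigotimes_ix_{w_i}\Big|\le\sum_{i\le l}\big|\operatorname{Cov}(e_{Z_{w_1},\dots,Z_{w_{i-1}}},e_{Z_{w_i}}\mid\mathcal O)\big|. \tag{6}$$
So the left side of (6) tends to zero in mean for observations $o(1)$-near $a$. Also, $\operatorname{avg}\|\Gamma_{ij}\|^2$ is small outside an exponentially unlikely event. The covariance matrix $\boldsymbol\Gamma$ of all the labels is positive semidefinite, so $\sum_i\|\Gamma_{ij}\|^2\le K\|\boldsymbol\Gamma\|_{\rm op}\le K\|\boldsymbol\Gamma\|_{\rm HS}$. Hence, for every $\zeta>0$, there is $\eta>0$ such that observations $\eta$-near $a$ satisfy
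$$\mathbb P\big(\max_j\operatorname{avg}_i\|\Gamma_{ij}\|^2>\zeta^2\big)\le e^{-\eta n}. \tag{7}$$

**Lemma 4.** *Let $V$ be smooth and convex, and $\zeta>0$. Fix a positive amount of extra data: pins, or, if $V$ depends only on $\Pi x$, half-edges or hints. There is $\eta>0$ such that the following holds for large $n$. Suppose that $\mathcal O_1,\mathcal O_2$ are $\eta$-near $a$, and that $\mathbb P(\hat\mu(V)\ge u)\ge e^{-\eta n}$ for $\mathcal O_1$. Then, for $\mathcal O_2$ together with the extra data, $\mathbb P(\hat\mu(V)<u-\zeta)\le e^{-\eta n}$.*

**Lemma 5.**

1. *If the posterior converges to $\nu$ at $a$ along a subsequence, then $T_a\nu=\nu$.*
2. *Add to a setting $a$ the labels of $k$ i.i.d. uniform nodes. For each $R$, there are $K$ and $c_l\ge0$, with $\sum_lc_lu^l<\infty$ for all $u$, such that*
$$\mathbb E\hat\mu(V_0)\le4\,\mathbb E\,T_a^R\hat\mu(V_0)+K\frac{k+1}n+\sum_lc_l\,\mathbb E\Big|\pi_{w_1\dots w_l}-\bigotimes_ix_{w_i}\Big|^2 .$$

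Every sequence of sizes has a subsequence $\mathcal N$ along which $\bar\mu_n(a')$ converges for all rational $a'$. Let $\nu_a$ be the limit of these limits as $a'$ decreases to $a$, strictly in every coordinate. The family $\nu_a$ depends on $\mathcal N$. It is nondecreasing and right-continuous in $a$.

**Lemma 6.**

1. *If $a_n\to a$, every limit point of $\bar\mu_n(a_n)$ along $\mathcal N$ is $\preceq\nu_a$. It is $\succeq\nu_{a'}$ if $a'$ is obtained from $a$ by decreasing $\varepsilon$.*
2. *The posterior converges to $\nu_a$ at $a$ along $\mathcal N$ if $\nu_\cdot$ is left-continuous in $\varepsilon$ at $a$. The same holds if $\nu_a$ is coarse and $\nu_\cdot$ is left-continuous in $h$ or in $p$ at $a$.*
3. *$T_a\nu_a=\nu_a$ for all $a$.*
4. *If $p=\beta=0$, there are $n_j\to\infty$ and $a_j\to a$ such that $\bar\mu_{n_j}(a_j)$ converges to a fixed point $\nu$ of $T_a$ with $\limsup_nF_n(a)\le\mathcal B_a(\nu)$.*

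*Proof.* Let $V$ be smooth and convex. Apply Lemma 4 with $\mathcal O_1$ near $a$, and with $\mathcal O_2$ and the extra pins taken from a rational setting above $a$. This shows that $\hat\mu(V)\le\nu_a(V)+\zeta$ near $a$, outside an exponentially unlikely event.

Now let $a'$ be obtained from $a$ by decreasing $\varepsilon$. Apply the lemma with $\mathcal O_1$ a rational setting just above $a'$. This gives $\hat\mu(V)\ge\nu_{a'}(V)-\zeta$ near $a$, in the same sense. If $V$ depends only on $\Pi x$, we may decrease $h$ or $p$ instead.

Parts 1 and 2 follow, since smooth functions are differences of smooth convex ones. In the coarse case we also use the upper bound for $V_0$. Part 3 follows from Lemma 5 at continuity points in $\varepsilon$, and then everywhere by right-continuity.

For part 4, put $H_n=nF_n$, and let $\mathcal O^-$ be $\mathcal O$ with node $n$ erased. Then
$$H_n(a)=H(Z_{<n}\mid\mathcal O^-)+H(Z_n\mid\mathcal O)-I(Z_{<n};\text{edges at }n\mid\mathcal O^-,Z_n).$$
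Suppose that the posterior converges to $\nu$ at $a$. By (3) and decorrelation, the first term is
$$H_{n-1}(a)+\tfrac s2\{\mathcal E(\iota,\iota)-\mathcal E(\nu,\nu)\}+o(1).$$
The second tends to $\nu(\mathcal H)=T_a\nu(\mathcal H)$. Adding the edges at $n$ gradually shows that the information term tends to $s\,\mathcal E(\iota,\iota-\nu)$. Hence $H_n(a)-H_{n-1}(a)\to\mathcal B_a(\nu)$.

These increments are bounded. Average them over $[\varepsilon,\varepsilon+1/j]$, and choose $\mathcal N$ along which the averages attain their limit superior. By dominated convergence, there is a continuity point $a_j$ in this window with $\mathcal B_{a_j}(\nu_{a_j})\ge\limsup_nF_n(a)-K/j$. Let $j\to\infty$ along a subsequence. ∎

### 4.3. Convergence of the posterior distribution

**Proposition 3.** *For every $s<1$, the posterior converges to $\mu$ at $a_s$.*

*Moreover, for $s_1<1$ there is $p_0>0$ with the following property. If $a=(s,1-s,p,\beta,0)$ with $s\le s_1$, $0<p\le p_0$ and $\beta\le p_0$, the posterior converges at $a$ to $\mu_a=\lim_rT_a^r\mu$. This state is coarse, $\mu_a\succeq\mu$, and $\mathsf d(\mu,\mu_a)\le K(p+\beta)$.*

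*Proof.* Write $\nu_{s,h}$ for $\nu_{(s,h,0,0,0)}$. Call $s$ *good* if, for every $\mathcal N$, both $\nu_{s,1-s}$ and $\lim_{h\uparrow1-s}\nu_{s,h}$ equal $\mu$. By Lemma 6(2), the posterior then converges to $\mu$ at $a_s$ along the full sequence. The value $0$ is good, since $\nu_{0,h}=T(h\mu)$.

*Step 1: if $s_0<1$ is good, so are slightly larger values.* Let $s>s_0$ and $h<1-s$, with $(s,h)$ close to $(s_0,1-s_0)$. The states $\nu^-=\nu_{s_0,h}$ and $\nu^+=\nu_{s,1-s_0}$ are close to $\mu$, uniformly in $\mathcal N$, and $\nu^-\preceq\mu\preceq\nu^+$. The two states in the definition of goodness at $s$ lie between $\nu^-$ and $\nu^+$ and are fixed by $T_{a_s}$. By Lemma 3, $T_{a_s}^{jR}\nu^\pm\to\mu$. So both states equal $\mu$.

*Step 2: if all values below $s\in(0,1)$ are good, so is $s$.* By (3), at each good $u$ the derivative of $F_n(a_u)$ tends to $-\frac12\mathcal E(\iota-\mu,\iota-\mu)$. Since $F_n(a_0)=T\mu(\mathcal H)$, we get
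$$F_n(a_s)\to\mathcal B_{a_s}(\mu). \tag{8}$$
For $u<s$ we have $\nu_{s,1-u}\succeq\nu_{u,1-u}=\mu$. Right-continuity gives $\nu_{s,1-s}\succeq\mu$ for every $\mathcal N$.

Let $a=(s,1-s,0,0,\tau)$ with $\tau$ small, and let $\nu^\tau$ be given by Lemma 6(4). By Lemma 6(1), $\nu^\tau\succeq\mu$. By (8), any limit point of $\nu^\tau$ as $\tau\to0$ is a fixed point of $T_{a_s}$ with Bethe entropy at least that of $\mu$. Lemma 2 shows that $\nu^\tau\to\mu$, and (5) then gives $\mathsf d(\nu^\tau,\mu)=O(\tau)$. By (4), and (1) applied in each argument of $\mathcal E$,
$$\limsup_nF_n(a)\le\mathcal B_a(\nu^\tau)=\mathcal B_a(\mu)+O(\tau^2). \tag{9}$$
The right side is $\mathcal B_{a_s}(\mu)-\tau\mu(\mathcal H)+O(\tau^2)$. On the other hand, (3) and Lemma 6(1) show that the left side is at least $\mathcal B_{a_s}(\mu)-\tau\nu_{s,1-s}(\mathcal H)-O(\tau^2)$, for every $\mathcal N$. Thus $\nu_{s,1-s}(\mathcal H)\ge\mu(\mathcal H)$. Strict concavity of $\mathcal H$ gives $\nu_{s,1-s}=\mu$.

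Now take $a=(s,1-s-\tau,0,0,0)$. This time $\nu^\tau\preceq\mu$, by Lemma 6(1) and what has just been proved, and (9) follows in the same way. Put $\nu^-=\lim_{h\uparrow1-s}\nu_{s,h}\preceq\mu$. Comparing (9) with the formula for $\partial_hF_n$ gives $\mathcal E(\nu^-,\mu)\ge\mathcal E(\mu,\mu)$. In a martingale coupling $(y,x)$ of $\nu^-$ and $\mu$, strict convexity of $\varphi$ forces $(x-y)^\top Cx'=0$ for $\mu$-almost every $x'$. Both $x$ and $y$ are coarse, so Lemma 1 gives $Cx=Cy$. Hence $\nu^-=T_{a_s}\nu^-=T_{a_s}\mu=\mu$.

Steps 1 and 2 show that all $s<1$ are good.

*Step 3: small $p$ and $\beta$.* We have $T_a\mu\succeq\mu$, so $\mu_a$ is the smallest fixed point of $T_a$ above $\mu$, and it is coarse. For every $\mathcal N$, the state $\nu_a$ is a fixed point above $\mu$. It is close to $\mu$ when $p_0$ is small, uniformly in $s\le s_1$ by compactness. Lemma 3 gives $\nu_a=\mu_a$. Minimality gives left-continuity in $p$. We conclude by Lemma 6(2) and (5). ∎

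The posterior also carries very little information about groups within a block. Extend $\bar C$ to $\mathcal Q$ through the blocks, and put
$$\phi_{ij}=\mathbb E[(C-\bar C)_{Z_iZ_j}\mid\mathcal O].$$

**Proposition 4.** *After decreasing $p_0$, we have $\mathbb E\operatorname{avg}\phi_{ij}^2\le K/n$, uniformly over $a=(s,1-s,p,\beta,0)$ with $s\le s_1$ and $p,\beta\le p_0$.*

*Proof.* Let $m(k)$ be the value of $\mathbb E\hat\mu(V_0)$ when the labels of $k$ uniform nodes are added to $\mathcal O$. It is nondecreasing in $k$ and in $p$. Since $(C-\bar C)x=C\xi x$, conditioning on $Z_j$ gives $\mathbb E\operatorname{avg}\phi_{ij}^2\le Km(1)$.

The formula for $T_a$ shows that $T_a\hat\mu(V_0)\le K\hat\mu(V_0)$. Apply Lemma 3(2) to the state $T_a\hat\mu$, with $\zeta$ small. We obtain an integer $R$ such that $4T_a^R\hat\mu(V_0)\le\frac12\hat\mu(V_0)$ whenever $\hat\mu$ is close to $\mu$. By Proposition 3, this fails with exponentially small probability if $p,\beta\le2p_0$ and $k\le\eta n$.

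In (6), split $e_{Z_{w_i}}$ into $\xi e_{Z_{w_i}}+\Pi e_{Z_{w_i}}$. The covariance with the first part has mean squared Euclidean norm at most $m(k+l)-m(k)$. For the second part, differentiate in $p$:
$$\partial_p\mathbb E\|\pi_{w_1\dots w_{i-1}}\|^2\ge c\,n\,\mathbb E\big\|\operatorname{Cov}(e_{Z_{w_1},\dots,Z_{w_{i-1}}},e_{\bar Z_{w_i}}\mid\mathcal O)\big\|^2 .$$
The average of this covariance term over $p\in[p_0,2p_0]$ is therefore at most $K/n$.

Let $\bar m(k)$ be the average of $m(k)$ over this interval. Lemma 5 gives
$$\bar m(k)\le\tfrac12\bar m(k)+K\frac{k+1}n+\sum_lc_l'\,\{\bar m(k+l)-\bar m(k)\},$$
where the $c_l'$ again have all exponential moments. For $k>\eta n$ this holds trivially, after increasing $K$. Choose $\lambda<1$ such that $\sum_lc'_l(\lambda^{-l}-1)\le\frac14$. Multiplying by $\lambda^k$ and summing gives $\sum_k\lambda^k\bar m(k)\le K/n$. Hence $m(1)\le K/n$ for all $p\le p_0$. ∎

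## 5. Comparison with the quotient

This section proves Proposition 1. Fix $s_1\in(t,1)$, and take $p_0$ small enough for Proposition 4, and for Proposition 3 applied to both $\theta$ and $\theta/\mathcal P$. Put $p_1=\frac12p_0e^{-K_1}$ and $\beta=p_1$. The constant $K_1$ is specified in (15) and does not depend on $p_1$. We consider the settings
$$a=(s,1-s,p,\beta,0),\qquad s\le s_1,\quad p_1\le p\le p_0 .$$

### 5.1. A uniform bound on the divergence

Let $\mathbb P$ and $\mathbb P'$ be the laws of $\mathcal O$ under $\theta$ and under $\theta/\mathcal P$. Put $D(s,p)=\mathrm{KL}(\mathbb P\,\|\,\mathbb P')$, so that $D(0,p)=0$.

In this section, $x_i$, $\hat\mu$ and $\Gamma_{ij}$ refer to the posterior of the *blocks* under $\mathbb P$. Primed symbols refer to the posterior under $\mathbb P'$, computed from the same data. Put
$$\delta_i=x_i-x_i',\qquad \hat b=\operatorname{avg}\|\delta_i\|^2,\qquad b=\mathbb E\hat b,\qquad g=\mathbb E\operatorname{avg}\|\Gamma_{ij}-\Gamma'_{ij}\|^2 .$$
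Let $W_{ij},W'_{ij}$ be the posterior means of $(C_\beta)_{Z_iZ_j}$ and $(\bar C_\beta)_{\bar Z_i\bar Z_j}$ in the respective models. With $\mathrm{kl}(u,u')=u\log(u/u')-u+u'$, the chain rule gives
$$\partial_sD=\frac1n\sum_{i<j}\mathbb E\,\mathrm{kl}(W_{ij},W'_{ij})-\sum_i\mathbb E\int\mathrm{kl}(x_i^\top\bar Cy,\,x_i'^\top\bar Cy)\,\mu(dy), \tag{10}$$
$$\partial_pD=\sum_i\mathbb E\int\mathrm{kl}(\langle v,x_i\rangle,\langle v,x_i'\rangle)\,dv\ \ge\ c\,nb. \tag{11}$$

Let $\mathcal G_\zeta$ be the event that $\hat\mu$ and $\hat\mu'$ are within Wasserstein distance $\zeta$ of $\mu_a$, and that $\operatorname{avg}_i\|\Gamma_{ij}\|^2$ and $\operatorname{avg}_i\|\Gamma'_{ij}\|^2$ are at most $\zeta^2$ for all $j$. By Proposition 3, (7) and compactness, the unprimed conditions fail with exponentially small $\mathbb P$-probability. The primed ones fail with exponentially small $\mathbb P'$-probability. Since $\mathbb P(A)\log(1/\mathbb P'(A))\le D+\log2$, we get $\mathbb P(\mathcal G_\zeta^c)\le K_\zeta(1+D)/n$. Consequently,
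$$\Xi:=\mathbb E\operatorname{avg}(\|\Gamma_{ij}\|+\|\Gamma'_{ij}\|)(\|\delta_i\|+\|\delta_j\|)^2\le K\zeta b+K_\zeta\frac{1+D}n. \tag{12}$$

Call a quantity *negligible* if, for every $\eta>0$, it is at most $\eta b+K_\eta\{g+(1+D)/n\}$. Sums and constant multiples of negligible quantities are negligible. So are $\Xi$, $\sqrt{bg}$, $\mathbb P(\mathcal G_\zeta^c)$ and, by Proposition 4, $\mathbb E\operatorname{avg}\phi_{ij}^2$.

*Step 1: the covariances.* Adding a hint $v$ at node $j$ changes $x_i$ by $\Gamma_{ij}v/\langle v,x_j\rangle$, and changes $x_i'$ similarly. So $\delta_i$ changes by
$$\nabla\delta_i=\frac{(\Gamma_{ij}-\Gamma'_{ij})v}{\langle v,x_j\rangle}+O(\|\Gamma'_{ij}\|\,\|\delta_j\|). \tag{13}$$
The total rate of hints does not depend on the label. Therefore
$$\partial_pb=\sum_j\int\mathbb E\,\langle v,x_j\rangle\operatorname{avg}_i\{2\langle\delta_i,\nabla\delta_i\rangle+\|\nabla\delta_i\|^2\}\,dv .$$
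The vector $\int v\,dv$ is constant, so it is annihilated by $\Gamma_{ij}$ and $\Gamma'_{ij}$. The covariance matrix of $v$ is a multiple of the identity. It follows that
$$g\le K(\partial_pb/n+\Xi). \tag{14}$$

*Step 2: the mean difference.* For $v\in\mathcal C$, put
$$M(v)=\operatorname{avg}_i\Big(\delta_i-x_i'\frac{\langle v,\delta_i\rangle}{\langle v,x_i'\rangle}\Big),\qquad M_*=\sup_v\|M(v)\| .$$
We claim that $\mathbb EM_*^2$ is negligible. The function $M$ is $K\hat b^{1/2}$-Lipschitz. Hence $M_*^2$ is at most $\eta\hat b$ plus a finite sum of terms $M_f^2$, where $M_f=\int\langle f(v),M(v)\rangle\,dv$ and each $f$ is deterministic and bounded. It suffices to treat one $M_f$.

Consider the statistic
$$S=\sum_{\text{hints }(i,v)}f(v)_{\bar Z_i}/v_{\bar Z_i}.$$
It is a sum of $n$ i.i.d. variables with exponential moments, and it has the same law in both models. Put $X=\mathbb E'[S\mid\mathcal O]-\mathbb ES$. By Jensen's inequality, $\mathbb E'e^{uX}\le e^{Ku^2n}$ for $|u|\le1$. Thus $\mathbb E'\exp\{c\min(X^2/n,n)\}\le K$, and the Donsker–Varadhan inequality gives $\mathbb E\min(X^2/n,n)\le K(1+D)$. Since $|X|$ is at most a constant times $n$ plus the number of hints, $\mathbb EX^2\le Kn(1+D)$. Also $\operatorname{Var}\mathbb E[S\mid\mathcal O]\le Kn$. Therefore
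$$\Sigma:=\mathbb E[S\mid\mathcal O]-\mathbb E'[S\mid\mathcal O]=\sum_{\text{hints }(i,v)}\langle f(v)/v,\delta_i\rangle$$
satisfies $\mathbb E\Sigma^2\le Kn(1+D)$.

Let a superscript $+$ denote the value after adding the hint $(j,v)$. The Mecke formula for Poisson processes gives
$$\mathbb E[\Sigma M_f]=p\sum_j\int\mathbb E\big[\langle v,x_j\rangle\,\langle f(v)/v,\delta_j^+\rangle\,M_f^+\big]\,dv .$$
By Bayes' formula, $\langle v,x_j\rangle\,\delta_j^+/v$ is exactly the $j$-th term of $M(v)$. If $M_f^+$ were replaced by $M_f$, the right side would thus equal $pn\,\mathbb EM_f^2$. By (13),
$$|M_f^+-M_f|\le K\operatorname{avg}_i\{\|\Gamma_{ij}-\Gamma'_{ij}\|+\|\Gamma'_{ij}\|(\|\delta_i\|+\|\delta_j\|)\}.$$
Hence $\mathbb EM_f^2\le\mathbb E[\Sigma M_f]/(pn)+K(\sqrt{bg}+\Xi)$. The Cauchy–Schwarz inequality proves the claim.

*Step 3: $\mathbb E\hat b^{3/2}$ is negligible.* The derivative of $M$ at the vector of ones is $-\operatorname{avg}x_i'\delta_i^\top$. The second derivatives of $M$ are bounded, so this matrix has norm at most $KM_*^{1/2}$. On $\mathcal G_\zeta$, it follows that
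$$\hat b=\operatorname{avg}(\|x_i\|^2-\|x_i'\|^2)-2\operatorname{avg}\langle x_i',\delta_i\rangle\le K\zeta+KM_*^{1/2}.$$
Take $\zeta$ small compared with $\eta^2$. On $\mathcal G_\zeta$, either $\hat b\le\eta^2$ or $M_*\ge c\eta^4$. In both cases $\hat b^{3/2}\le\eta\hat b+K_\eta M_*^2$, and Step 2 applies.

*Step 4: edges against half-edges.* Put $w_{ij}=x_i^\top\bar C_\beta x_j$ and $A_{ij}=\delta_i^\top\bar C_\beta x_j$. Then
$$W_{ij}-W_{ij}'=A_{ij}+A_{ji}+r_{ij},\qquad |r_{ij}|\le|\phi_{ij}|+K\|\Gamma_{ij}-\Gamma'_{ij}\|+K\|\delta_i\|\|\delta_j\| .$$
So $\mathbb E\operatorname{avg}r_{ij}^2$ is negligible. Write $\mathrm{kl}(u,u')=(u-u')^2\varrho(u,u')$, where $\varrho$ is smooth, and expand the square.

In the term $A_{ij}^2$, replace $\varrho(W_{ij},W'_{ij})$ by $\varrho(w_{ij},w_{ij}-A_{ij})$. The error is at most
$$K\|\delta_i\|^2(|\phi_{ij}|+\|\Gamma_{ij}\|+\|\Gamma'_{ij}\|+\|\delta_j\|).$$
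Treat $A_{ji}^2$ symmetrically. In the term $A_{ij}A_{ji}$, replace $\varrho(W_{ij},W'_{ij})$ by $1/(2w_{ij})$. The error is at most
$$K\|\delta_i\|\|\delta_j\|(|\phi_{ij}|+\|\Gamma_{ij}\|+\|\Gamma'_{ij}\|+\|\delta_i\|+\|\delta_j\|).$$
These errors, and the terms containing $r_{ij}$, are negligible in mean. Up to a negligible quantity, the first sum in (10) divided by $n$ is therefore at most
$$\mathbb E\operatorname{avg}_i\int\mathrm{kl}(x_i^\top\bar C_\beta y,\,x_i'^\top\bar C_\beta y)\,\hat\mu(dy)+\frac12\,\mathbb E\operatorname{avg}\frac{A_{ij}A_{ji}}{w_{ij}} .$$

In the second term, fix $j$ and put $v=\bar C_\beta x_j$. Then
$$\operatorname{avg}_i\frac{x_i\langle v,\delta_i\rangle}{\langle v,x_i\rangle}=M(1)-M(v)+O(\hat b).$$
So the second term is at most $K\,\mathbb E[\hat b^{1/2}(M_*+\hat b)]$, which is negligible.

In the first term, the integrand and its derivatives in $y$ and $\beta$ are $O(\|\delta_i\|^2)$. Replacing $\hat\mu$ by $\mu_a$ has a negligible cost. Replacing $\mu_a$ by $\mu$ and $\beta$ by $0$ costs at most $K(p+\beta)b$, by (1) and Proposition 3. What remains cancels with the second sum in (10).

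Thus $\partial_sD/n$ is at most $Kpb$ plus a negligible quantity, where $K$ does not depend on $p_1$. Take $\eta=p_1$ in the definition of negligibility. Eliminate $g$ by (14) and (12), with $\zeta$ small enough. Together with (11), this gives
$$\partial_sD\le K_1\,p\,\partial_pD+K_2(1+D)+K_3\,\partial_pb. \tag{15}$$

*Step 5: integration.* Put $\mathcal D(s)=\int_{p_0/2}^{p_0}D(s,ue^{-K_1s})\,du$. The function $b$ is bounded, so the integral of the last term of (15) is bounded. Hence $\mathcal D'\le K(1+\mathcal D)$. Since $\mathcal D(0)=0$, the value $\mathcal D(s_1)$ is bounded uniformly in $n$. Discarding half-edges and hints decreases the divergence. With $\theta^+=(\alpha,s_1C_\beta)$, we obtain in the Poisson model
$$\limsup_n\mathrm{KL}(\mathbb P_{\theta^+}\,\|\,\mathbb P_{\theta^+/\mathcal P})<\infty. \tag{16}$$

### 5.2. Mutual contiguity

We return to Bernoulli edges. By (16), $\mathbb P_{\theta^+}$ is contiguous to $\mathbb P_{\theta^+/\mathcal P}$.

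Fix $u\in(t/s_1,1)$ and let $N=\lceil n/u\rceil$. From a graph on $N$ nodes, keep the first $n$. Pass each pair independently through the binary channel
$$\mathsf K(0,1)=\frac{t\beta}n,\qquad \mathsf K(1,1)=\frac{t\beta}n+\frac{tN}{s_1n}.$$
This turns $\theta^+$ into $t\theta$, and $\theta^+/\mathcal P$ into $t\theta/\mathcal P$. So $\mathbb P_{t\theta}$ is contiguous to $\mathbb P_{t\theta/\mathcal P}$.

For the converse we use reverse hypercontractivity [19] in the following form. In a product of finite probability spaces, let $\omega'$ be obtained from $\omega$ by resampling each coordinate independently with probability $\gamma>0$. If two sets $A,B$ have probability at least $\zeta$, then $\mathbb P(\omega\in B,\,\omega'\in A)\ge\zeta^{K(\gamma)}$.

Let $\mathbb P'$ now denote the quotient model on $N$ nodes followed by the channel. Let $L$ be the likelihood ratio of $\theta^+$ to $\theta^+/\mathcal P$ on $N$ nodes, and $B=\{L\ge\frac12\}$. This event has probability at least $\frac12$ under $\theta^+$. By contiguity, $\mathbb P'(B)\ge c$.

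Let $A$ be an event for the output graph, with $\mathbb P'(A)\ge\zeta$. We must bound $\mathbb P_{t\theta}(A)$ from below. Likelihood ratios are invariant under permutations of the nodes, so we may assume that $A$ is invariant too.

Then $\mathbb P'(A\mid\bar Z)$ depends only on the block counts among the first $n$ nodes, and $\mathbb P'(B\mid\bar Z)$ only on the counts among all $N$ nodes. By the local limit theorem, on bounded windows at scale $\sqrt n$, the joint law of these two count vectors dominates a constant times the product of their laws. So, with probability bounded below, both $\mathbb P'(A\mid\bar Z)\ge\zeta/2$ and $\mathbb P'(B\mid\bar Z)\ge c/2$.

Given $\bar Z$, each pair has a Bernoulli law $\chi$ with parameter of order $1/n$. For a fixed small $\gamma$, we have $\mathsf K(x,\cdot)\ge\gamma\,\chi\mathsf K$ for $x=0,1$. Hence $\mathsf K$ factors as resampling from $\chi$ with probability $\gamma$, followed by the channel $(\mathsf K-\gamma\chi\mathsf K)/(1-\gamma)$. Apply reverse hypercontractivity to $B$ and to the set of resampled graphs that lead to $A$ with probability at least $\zeta/4$. This gives $\mathbb P'(A\cap B)\ge c(\zeta)>0$. Finally,
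$$\mathbb P_{t\theta}(A)=\mathbb E'[L1_A]\ge c(\zeta)/2 .$$
This proves Proposition 1. ∎

## Appendix: Technical proofs

### Proof of Lemma 2

Let $(y,x)$ and $(Y,X)$ be independent martingale couplings of $\nu_1\preceq\nu_1'$ and $\nu_2\preceq\nu_2'$. Conditioning gives
$$\mathcal E(\nu_2'-\nu_2,\nu_1'-\nu_1)=\mathbb E\,\mathrm{kl}\Big(X^\top Cx,\ \frac{(X^\top Cy)(Y^\top Cx)}{Y^\top Cy}\Big)\ge0. \tag{17}$$
Suppose that $\nu$ and $T_a\nu$ are comparable, and put $d=T_a\nu-\nu$. For $u\in[0,1]$,
$$T_a(\nu+ud)-(\nu+ud)=\{T_a(\nu+ud)-T_a\nu\}+(1-u)d .$$
Both terms are ordered in the same direction as $d$. By (4) and (17), $\mathcal B_a(T_a\nu)\ge\mathcal B_a(\nu)$. The iterates $T_a^r\nu$ are monotone, so they converge to a fixed point whose Bethe entropy is at least $\mathcal B_a(\nu)$.

Now let $\nu$ be as in the lemma, $d=\nu-\mu$ and $\nu_s=\mu+sd$. Expanding the quadratic terms gives
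$$\mathcal B_{a_s}(\nu)-\mathcal B_{a_s}(\mu)=\mathcal B(\nu_s)-\mathcal B(\mu)-\tfrac12s(1-s)\,\mathcal E(d,d).$$
The state $T\nu_s=\nu$ is comparable with $\nu_s$. By the first paragraph and optimality, $\mathcal B(\nu_s)\le\mathcal B(\mu)$.

It remains to exclude $\mathcal E(d,d)=0$. Let $(y,x)$ be a martingale coupling of $\mu$ and $\nu_s$, taken in increasing order. Through (2), it induces a martingale coupling $(Y,X)$ of their images $\mu$ and $\nu$. If $\mathcal E(d,d)=0$, then (17) gives
$$(X^\top Cx)(Y^\top Cy)=(X^\top Cy)(Y^\top Cx)$$
on the product of the supports. Take $(Y,X)=([z\,Cy],[z\,Cx])$, where $z=1_{\mathsf s}\alpha e^{-C\alpha}$. We get $\langle z,(Cx)^2\rangle\langle z,(Cy)^2\rangle=\langle z,Cx\,Cy\rangle^2$. So $Cx$ and $Cy$ are proportional on each side. Then $X=Y$ almost surely, and $\nu=\mu$. ∎

### Proof of Lemma 3

*An expansion.* Let $\|V\|_j$ be the largest derivative of $V$ on $\Delta$ of order between $2$ and $j$. For states $\nu,\nu'$, put $\vartheta=\nu'-\nu$ and $\|\vartheta\|_*=\sup\{\vartheta(V):\|V\|_2\le1\}$. Put
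$$\mathcal L_\nu V(x)=\int V(y\,C_\beta x)\,\nu(dy).$$
Differentiating the series for $T_a$ gives
$$(T_a\nu'-T_a\nu)(V)=\vartheta(s\mathcal L_{T_a\nu}V)+\mathcal R(V), \tag{18}$$
$$\mathcal R(V)=s^2\int_0^1(1-u)\iiint V(y\,C_\beta x\,C_\beta x')\,T_a(\nu+u\vartheta)(dy)\,\vartheta(dx)\,\vartheta(dx')\,du .$$
The measure $\vartheta$ annihilates linear functions. So $|\mathcal R(V)|$ is at most $K\|V\|_4\|\vartheta\|_*^2$. It is also at most $K\|V\|_2$ times the squared Wasserstein distance between $\nu$ and $\nu'$.

Write $\mathcal L$ for $\mathcal L_\mu$ at $\beta=0$. Then $\mathcal L^rV(x)=\mathbb EV(Nx)$, where $N=\operatorname{diag}(y_1)C\cdots\operatorname{diag}(y_r)C$ and the $y_i$ are i.i.d. with law $\mu$. Let $\tau(N)$ be the largest value of $\|[Ne_q]-[Ne_l]\|$ over groups $q,l$ on the same side. Put $\chi_0=1$ and $\chi_r=\mathbb E[\,|N\alpha|\,\tau(N)^2]$.

Since $C$ is positive, $|Ne_q|$ is comparable to $|N\alpha|$, uniformly in $N$. All derivatives of $x\mapsto[Nx]$ up to order four are therefore $O(\tau(N))$. Subtracting from $V$ its affine approximation at a point $[Nx_0]$ gives
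$$\|\mathcal L^rV\|_j\le K\chi_r\|V\|_j\qquad(j=2,4). \tag{19}$$
In the other direction, $(\iota-\mu)(\mathcal L^rV_2)$ is an integral over $\mu$ of Jensen gaps. On each side, $\mu$ has an atom at $[1_{\mathsf s}\alpha e^{-C\alpha}]$, and this vector charges every group of the side. Hence, for $r\ge1$,
$$c\chi_r\le(\iota-\mu)(\mathcal L^rV_2)\le K\chi_r. \tag{20}$$

*The growth rate $\rho=\limsup_r\chi_r^{1/r}$ is at most $1$.* Let $a=(1,0,0,0,\varepsilon)$ and $\nu_0=T_a\mu=\mu+\varepsilon(\iota-\mu)$. Let $\mu_\varepsilon$ be the increasing limit of $T_a^r\mu$. By the proof of Lemma 2, $\mathcal B_a(\mu_\varepsilon)\ge\mathcal B_a(\mu)$. So every limit point of $\mu_\varepsilon$ as $\varepsilon\to0$ is a maximizer above $\mu$, and equals $\mu$ by optimality. Since $\mu\preceq T^r\nu_0\preceq\mu_\varepsilon$, the numbers $d_r=\mathsf d(T^r\nu_0,\mu)$ tend to zero with $\varepsilon$, uniformly in $r$. By (1), (18) and (19),
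$$d_r=\varepsilon(\iota-\mu)(\mathcal L^rV_2)+O\Big(\sum_{j<r}\chi_{r-1-j}\,d_j^2\Big).$$

Suppose that $\rho>1$, and choose $1<\rho_0<\rho<\rho_1<\rho_0^2$. Then $\chi_r\le K\rho_1^r$. There are arbitrarily large $R$ such that $\chi_r\le\chi_R\rho_0^{r-R}$ for all $r\le R$. Take $\varepsilon=\gamma/\chi_R$, with $\gamma$ small and fixed. By induction, $d_r\le K\gamma\rho_0^{r-R}$ for $r\le R$, and the error term is $O(\gamma^2\rho_0^{2(r-R)})$. By (20), $d_R\ge c\gamma/2$. But $\varepsilon\to0$ as $R\to\infty$, a contradiction.

Thus $s^r\chi_r$ decays exponentially, uniformly in $s\le s_1$. Below, $R$ is fixed, and $o(1)$ refers to $|a-a_s|\to0$ and $\nu,\nu'\to\mu$. The operators in (18) then converge to $\mathcal L$.

*Part 1.* Iterate (18) with $V=V_2$. By (1) and (19),
$$\mathsf d(T_a^R\nu,T_a^R\nu')\le\{Ks^R\chi_R+o(1)\}\,\mathsf d(\nu,\nu').$$
Choose $R$ large.

*Part 2.* Put $m=\nu(V_0)$, which tends to zero. Let $\Pi\nu$ be the image of $\nu$ under $\Pi$, and $\vartheta_r=T_a^r\nu-T_a^r\Pi\nu$. The states $T_a^r\Pi\nu$ are coarse. They are at Wasserstein distance $O(\sqrt m)$ from $T_a^r\nu$.

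Iterating (18) with the second bound on $\mathcal R$ gives $\vartheta_r(V)=\vartheta_0(s^r\mathcal L^rV)+o(\sqrt m)$, uniformly over $\|V\|_2\le1$. By (19),
$$\|\vartheta_r\|_*\le\{Ks^r\chi_r+o(1)\}\sqrt m .$$
Now iterate (18) with $V=V_0$, using the first bound on $\mathcal R$. The operators are taken at coarse states, so the images of $V_0$ vanish on coarse vectors together with their gradients. Hence
$$T_a^R\nu(V_0)=\vartheta_R(V_0)\le K\Big\{s^R\chi_R+\sum_{r<R}s^{R-1-r}\chi_{R-1-r}\,(s^r\chi_r)^2\Big\}m+o(m).$$
The expression in braces tends to zero as $R\to\infty$. ∎

### Proof of Lemma 4

For a family $y=(y_i)$ of probability vectors, define the score
$$\mathsf S(y,Z)=\operatorname{avg}\{V(y_i)+\langle\nabla V(y_i),e_{Z_i}-y_i\rangle\}.$$
If $y$ is computed from an observation, the conditional mean of $\mathsf S(y,Z)$ is at most $\hat\mu(V)$, with equality for $y=x$. Put $\zeta'=\zeta/10$. The event $E=\{\mathsf S(x(\mathcal O_1),Z)\ge u-\zeta'\}$ has probability at least $ce^{-\eta n}$. Below, $\omega$ denotes quantities that tend to zero with $\eta$.

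Fix the positions of the additional revealed labels. Build $(Z,\mathcal O_1)$ from $n$ independent blocks of variables. Block $i$ contains $Z_i$, the randomness for the data at $i$, and a Poisson process of potential edges $\{i,j\}$, $j>i$. These have rate $K/n$ and carry uniform marks, which decide whether they are kept.

A union bound shows that, outside an event of probability $e^{-n}$, every set of $\sqrt{6\eta}\,n$ nodes meets at most $\omega n$ potential edges. Remove this event from $E$. The blowing-up lemma [16] states that a set of probability at least $e^{-3\eta n}$ lies within Hamming distance $\sqrt{6\eta}\,n$ of a random point, with probability at least $1-e^{-3\eta n}$. We can also couple $\mathcal O_2$ with $\mathcal O_1$ so that their differences involve at most $\omega n$ nodes, outside an event of probability $e^{-n}$.

So, outside an event of probability $Ke^{-3\eta n}$, there are $(\tilde Z,\tilde{\mathcal O})\in E$ and a set $I$ of at most $\omega n$ nodes with the following properties. The labels $\tilde Z$ agree with $Z$ outside $I$. The data $\tilde{\mathcal O}$ agree with $\mathcal O_2$, except at nodes of $I$ and on pairs contained in $I$.

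For $z\in\mathcal Q^I$, consider the posterior marginals in the model of $\mathcal O_1$, given $Z_I=z$ and the remaining data. They can be computed from $\mathcal O_2$, and $x(\tilde{\mathcal O})$ is a convex combination of them. By sampling, it is within mean square distance $1/j$ of an average of $j$ of them. Fix $j$ large, and list all such averages over all choices of $I$. This list depends only on $\mathcal O_2$, has at most $e^{\omega n}$ elements, and contains some $y$ with $\mathsf S(y,Z)\ge u-3\zeta'$.

The extra data at node $i$ give a bounded unbiased estimator of $e_{Z_i}$ in the case of pins, and of $e_{\bar Z_i}$ in the other cases. Indeed, together with the side, the laws of these data are distinct for different blocks, by Lemma 1 in the case of half-edges. Distinct Poisson laws are linearly independent [22].

By Hoeffding's inequality, we can estimate all the scores in the list within $\zeta'$, outside an event of probability $e^{-cn}$, provided that $\eta$ is small. The best element of the list then has score at least $u-5\zeta'$, with probability at least $1-Ke^{-3\eta n}$. Conditioning on the observation and using Markov's inequality gives the result. ∎

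### Proof of Lemma 5

Expanding $T_a^R$ gives an integral over plane trees $\mathcal T$ of height at most $R$. Nodes of depth less than $R$ are *inner*. Each carries a mark with law $\kappa_a$ and a weight $s^j/j!$, where $j$ is its number of children. Denote this measure on marked trees by $d\mathcal T$. Then $\int K^{|\mathcal T|}d\mathcal T<\infty$ for every $K$. For states $\nu$,
$$T_a^R\nu(V)=\iint V(z_{\mathcal T}(x_1,\dots,x_l))\,\nu^{\otimes l}(dx)\,d\mathcal T,$$
where $x_1,\dots,x_l$ sit at depth $R$. The vector $z_{\mathcal T}$ is multilinear, so it extends linearly to laws on $\mathcal Q^l$. It satisfies $K^{-|\mathcal T|}\le|z_{\mathcal T}|\le K^{|\mathcal T|}$.

Choose a uniform root and reveal the edges that meet nodes at distance less than $R$ from it. Outside an event of probability $K(k+1)/n$, they form a tree whose set $I$ of inner nodes avoids the $k$ revealed nodes. Let $\mathcal O^{-I}$ be the observation with $I$ erased. Let $\pi_w^{-I}$ be the corresponding posterior of the labels at depth $R$.

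For a given placement of the tree, the joint probability of the root label and the data is a product of four factors:

- the probability of $\mathcal O^{-I}$;
- the weights of the marks;
- the factor $(s/n)^{|\mathcal T|-1}$;
- a vector $z'$, which is $z_{\mathcal T}(\pi_w^{-I})$ with the factors $e^{-sC_\beta\alpha}$ replaced by the exact probability of seeing no further edge at $I$.

If $\hat\alpha$ denotes the label frequencies outside $I$, then
$$|z'-z_{\mathcal T}(\pi_w^{-I})|\le K^{|\mathcal T|}\,\mathbb E\big[|\hat\alpha-\alpha|+1/n\mid\mathcal O^{-I}\big].$$
This error has second moment at most $K^{|\mathcal T|}/n$. Summing over placements cancels the powers of $n$, up to an error $K^{|\mathcal T|}(k+1)/n$. For bounded $V$, we obtain
$$\mathbb E\hat\mu(V)=\int\mathbb EV(z')\,d\mathcal T+O\Big(\frac{k+1}n\Big), \tag{21}$$
where $\mathcal O^{-I}$ has its unconditioned law and $w$ is uniform.

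For part 1, take $R=1$, $k=0$ and $V$ Lipschitz. The observation with the root erased is near $a$. Its posterior therefore decorrelates, and its empirical law tends to $\nu$. So (21) gives $\nu(V)=T_a\nu(V)$.

For part 2, we use the inequality
$$V_0(z')\le2V_0(z)+K^{|\mathcal T|}|z-z'|^2,$$
valid for vectors whose mass lies between $K^{-|\mathcal T|}$ and $K^{|\mathcal T|}$. It first replaces $z'$ by $z_{\mathcal T}(\pi_w^{-I})$. The function $V_0$ is convex and $\mathcal O^{-I}$ is part of $\mathcal O$, so Jensen's inequality then replaces $\pi_w^{-I}$ by $\pi_w$.

A second use of the inequality replaces $\pi_w$ by $\bigotimes_ix_{w_i}$. At the same time, in the exponential factors at depth $R-1$, it replaces $\alpha$ by the mean of $\hat\mu$. This mean is within $O(n^{-1/2})$ of $\alpha$ in $L^2$. The main term is now $4\,\mathbb ET_a^R\hat\mu(V_0)$. The coefficient $c_l$ is the integral of $K^{|\mathcal T|}$ over the trees with $l$ nodes at depth $R$. ∎

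### Proof of Proposition 2

Let $s<1$ be close to $1$, and put $\tau=(t-1)/2$. From the observed graph, extract three independent layers with intensities $s$, $\tau$ and $\tau$. Orient the edges of the last two layers by fair coin flips.

*A short list.* The *confusion matrix* of a classification $Z'\in\mathcal Q^n$ is $\operatorname{avg}e_{Z_i}e_{Z_i'}^\top$. Under $\theta$, in the setting $a_s$, Proposition 3 and (7) show that a posterior sample has confusion matrix converging in probability to
$$\Lambda=\int xx^\top\mu(dx).$$
With probability tending to one, at most $K(1-s)n$ nodes carry half-edges.

For each set $I$ of at most this size and each $z\in\mathcal Q^I$ compatible with the sides, draw one sample from the $\theta$-posterior. Condition it on the first layer, on $Z_I=z$, and on the absence of half-edges outside $I$. This gives a list of $e^{\omega n}$ classifications, where $\omega\to0$ as $s\to1$. Under $t\theta$, with probability tending to one, some member has confusion matrix $\Lambda+o(1)$.

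*The statistics.* For a classification in the list, let $Y_i$ record the side of $i$ and the numbers of second-layer arrows from $i$ to each class. Suppose that the true parameter is $t\theta'$ and that the confusion matrix is $\Lambda'$. Given the labels and the classification, the $Y_i$ are independent. For a node of group $q'$, the counts have a product Poisson law with means $\frac\tau2(C'\Lambda')_{q'\cdot}+O(1/n)$. Let $F'_{q'}$ be the law of $Y_i$ without the error term.

For $(\theta,\Lambda)$, Lemma 1 shows that two groups have the same law exactly when they lie in the same block. Write $F_A$ for the law in block $A$. These laws are linearly independent [22]. Choose a finite set $\mathcal Y$ on which they remain so.

Let $Y'_i$ count the third-layer arrows from $i$ to nodes $j$ with $Y_j=y$, for each $y\in\mathcal Y$. Apply Hoeffding's inequality successively to the labels and to the two layers. For every $\zeta>0$, outside an event of probability $e^{-cn}$, the empirical law of $(Y_i,Y_i')$ is within total variation distance $\zeta$ of
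$$\mathsf F(\theta',\Lambda')=\sum_{q'}\alpha'_{q'}\,F'_{q'}\otimes\bigotimes_{y\in\mathcal Y}\operatorname{Poisson}\Big(\frac\tau2\sum_{l'}C'_{q'l'}\alpha'_{l'}F'_{l'}(y)\Big).$$
The constant $c$ does not depend on $s$.

*Identification.* Suppose that $\mathsf F(\theta',\Lambda')=\mathsf F(\theta,\Lambda)$. Linear independence of Poisson laws gives a side-preserving map $\psi$ from the groups of $\theta'$ onto $\mathcal P$. It satisfies $\alpha'(\psi^{-1}A)=\alpha(A)$ and $F'_{q'}=F_{\psi(q')}$, and the means of the second coordinates agree as well. By the choice of $\mathcal Y$,
$$\sum_{l'\in\psi^{-1}B}C'_{q'l'}\alpha'_{l'}=\bar C_{\psi(q')B}\,\alpha(B)\qquad\text{for all }q'\text{ and }B.$$
Thus $\theta/\mathcal P$ is a quotient of $\theta'$, contrary to the assumption.

By compactness, $\mathsf F(\theta',\Lambda')$ stays at distance at least $4\zeta>0$ from $\mathsf F(\theta,\Lambda)$, uniformly in $\Lambda'$. Decide in favour of $t\theta$ if some member of the list gives an empirical law within $2\zeta$ of $\mathsf F(\theta,\Lambda)$. Under $t\theta$, this happens with probability tending to one. Under $t\theta'$, it has probability at most $e^{(\omega-c)n}$, which tends to zero if $s$ is close enough to $1$. ∎
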